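\documentclass[journal,onecolumn]{IEEEtran}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]

\newcommand{\ma}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Tight Bounds For One-Probe Membership Schemes And Restricted Isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A one-probe membership scheme stores a set of at most $n$ keys from a universe of size $m$ so that each query is answered by reading one bit, with error probability at most $\ep$. Buhrman, Miltersen, Radhakrishnan and Venkatesh showed in 2000 that the optimal space lies between $\Omega(n\log m/(\ep\log(1/\ep)))$ and $O(n\log m/\ep^2)$. In this paper we close the gap for all $\ep\geq e^{-n}$, where the optimal space is $\Theta(\min\{m,n\ep^{-2}\log(em/n)\})$. For smaller $\ep$ this formula can fail, and our lower bound is tight up to a factor $O(\log(1/\ep)/n)$. For all parameters we determine when the plain bit vector is optimal up to a constant factor. The proof is a counting version of the own-pattern argument for frameproof codes. We also prove the same bound for the number of rows of a matrix with the restricted isometry property in $\ell_1$ or $\ell_2$.
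\end{abstract}

\begin{IEEEkeywords}
Set membership, bit-probe model, own pattern, frameproof code, lossless expander, restricted isometry
\end{IEEEkeywords}

\section{Introduction}
\label{intro}

The static membership problem asks for a short representation of a set $S$ from which questions of the form ``is $u$ in $S$?'' can be answered quickly. The characteristic bit vector of $S$ answers each question with a single bit, but it is as long as the universe. Buhrman, Miltersen, Radhakrishnan and Venkatesh \cite{BMRV} discovered that one bit of a far shorter string is enough if the query algorithm may toss coins and occasionally err. Their bounds determine the optimal length when the error probability is a constant. They leave open how the length grows as the error probability decreases.

\subsection{Previous work}

Throughout, $1\leq n\leq m$ are integers, $0<\ep\leq1/4$, and $[m]=\{1,\ldots,m\}$. Implied constants are absolute unless a subscript says otherwise. An \emph{$(m,n,\ep)$ one-probe scheme} of length $s$ assigns a string $x(S)\in\{0,1\}^s$ to every $S\subseteq[m]$ with $|S|\leq n$. Given $u\in[m]$, a randomized algorithm reads at most one bit of $x(S)$ and announces whether $u\in S$. For every $S$ and $u$, the answer must be correct with probability at least $1-\ep$. Let $s(m,n,\ep)$ be the least length of such a scheme. The following two bounds are known.

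\begin{theorem}[\cite{BMRV}]\label{oldupper}
For $m\geq2$ we have $s(m,n,\ep)=O(n\ep^{-2}\ln m)$.
\end{theorem}

\begin{theorem}[\cite{BMRV}]\label{oldlower}
If $\ep\geq n/m^{1/3}$, then
$$s(m,n,\ep)=\Omega\Big(\frac{n\ln m}{\ep\ln(1/\ep)}\Big).$$
\end{theorem}

They differ by a factor $\ep^{-1}\ln(1/\ep)$, and as far as we know this gap has not been narrowed for general $n$. Explicit schemes were studied in \cite{TaShma}, and \cite{survey} is a survey of the bit-probe model.

The case $n=1$ is related to fingerprinting. A code is $w$-frameproof if, for each codeword and any $w$ others, the first differs from all the others in some coordinate. If $w\ep<1-\ep$, then the strings $x(\{u\})$ form a binary $w$-frameproof code. Indeed, otherwise the probability of accepting some $u$ on $x(\{u\})$ would be at most a sum of $w$ error probabilities. Shangguan, Wang, Ge and Miao \cite{SWGM} proved that $w$-frameproof codes over a fixed alphabet have rate $O(\ln w/w^2)$. Their proof rests on a dichotomy. Few codewords have a short \emph{own pattern}, that is, a pattern that occurs in no other codeword. Each remaining codeword can be covered by other codewords, one pattern at a time. For cover-free families, own subsets were used by Erd\H{o}s, Frankl and F\"uredi \cite{EFF}. The corresponding rate bound is due to D'yachkov and Rykov \cite{DR}, with combinatorial proofs by Ruszink\'o \cite{Rus} and F\"uredi \cite{Fur}. Theorem \ref{oldlower} was obtained by a reduction to cover-free families.

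A similar question arises in compressed sensing \cite{CT}, \cite{BGIKS}. For $p\in\{1,2\}$, let $N_p(m,n,\ep)$ be the least $N$ for which some real $N\times m$ matrix $A$ has the \emph{restricted isometry property}
\begin{equation}\label{rip}
(1-\ep)\|x\|_p^p\leq\|Ax\|_p^p\leq(1+\ep)\|x\|_p^p\qquad\text{for all $x\in\R^m$ with $|\supp x|\leq 2n$}.
\end{equation}

\begin{theorem}[\cite{BGIKS} for $p=1$, Chapter 9 of \cite{FR} for $p=2$]\label{ripupper}
$N_p(m,n,\ep)=O(n\ep^{-2}\ln(em/n))$.
\end{theorem}

For small $\ep$ it is known that $N_p=\Omega(n\ln(em/n))$, see \cite{DIPW} and Chapter 10 of \cite{FR}, and that $N_2=\Omega(\min\{m,n/\ep^2\})$, see Chapter 6 of \cite{FR}. A theorem of Alon \cite{Alon} gives $N_2=\Omega(\ln m/(\ep^2\ln(1/\ep)))$ for $\ep\geq m^{-1/2}$. We are not aware of an earlier lower bound for arbitrary matrices that matches Theorem \ref{ripupper} in all three parameters.

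\subsection{Main results}

Put
$$B(m,n,\ep)=\min\Big\{m,\ \frac{n\ln(em/n)}{\ep^2}\cdot\frac{n}{n+\ln(1/\ep)}\Big\}.$$
We prove that $s(m,n,\ep)=\Omega(B(m,n,\ep))$ for all parameters (Theorem \ref{main}). Together with the construction behind Theorem \ref{oldupper}, this gives
\begin{equation}\label{headline}
s(m,n,\ep)=\Theta\Big(\min\Big\{m,\ \frac{n\ln(em/n)}{\ep^2}\Big\}\Big)\qquad\text{whenever }\ep\geq e^{-n}.
\end{equation}
Thus the upper bound of \cite{BMRV} has the right dependence on $\ep$, with no logarithmic loss. A condition of the form $n=\Omega(\ln(1/\ep))$ is needed in \eqref{headline}. Without it, our lower bound is still tight when $m$ is polynomial in $1/\ep$. For all parameters, we show that the bit vector is optimal up to a constant factor exactly when
$$\ep^2=O\Big(\frac nm\min\{n,\ln(em/n)\}\Big).$$
Finally, we prove that $N_1$ and $N_2$ are $\Omega(B(m,n,\ep))$ for $\ep$ below an absolute constant, so that \eqref{headline} holds for them as well. Table \ref{table} compares the old and new bounds.

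\begin{table}[ht]
\centering
\caption{Orders of magnitude for small $\ep\geq e^{-n}$ and $m\geq(n/\ep)^3$}\label{table}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|l|l|}
\hline
 & previous lower bound & new lower bound (tight) \\\hline
$s$ & $n\ln m/(\ep\ln(1/\ep))$ & $n\ln m/\ep^2$ \\\hline
$N_1$ & $n\ln m$ & $n\ln m/\ep^2$ \\\hline
$N_2$ & $n\ln m+n/\ep^2+\ln m/(\ep^2\ln(1/\ep))$ & $n\ln m/\ep^2$ \\\hline
\end{tabular}
\end{table}

We use the dichotomy of \cite{SWGM} with two changes. First, it is applied to the probe distributions of the keys rather than to the stored strings, so the patterns carry weights. Second, one covered key is no longer a contradiction, since a scheme with two-sided error can repair a few such keys. We need a single set of at most $n$ keys that partly covers $n$ other keys at once. For this we count how often patterns are shared, and build the set greedily. The logarithm that appears in the frameproof bound then only limits the size of the pattern used in one of the $n$ steps, and this limit is harmless when $n\geq\ln(1/\ep)$.

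Section \ref{prelim} reduces schemes to expanding families and proves the lemma on shared patterns. Section \ref{lower} contains the lower bound for schemes, and Section \ref{ripsection} treats restricted isometries. The matching constructions are in Section \ref{upper}. Section \ref{concl} describes what remains open.

\section{Preliminaries}
\label{prelim}

For real vectors $f$ and $g$, we write $f\wedge g$ for the coordinatewise minimum and $f_+$ for the coordinatewise positive part.

\begin{definition}
Let $\mu_1,\ldots,\mu_m\in\R^N$ be probability vectors. For $S\subseteq[m]$, let $\mu_S$ be the coordinatewise maximum of the $\mu_u$ with $u\in S$, where $\mu_\emptyset=0$. The family is \emph{$(k,\delta)$-expanding} if $\|\mu_W\|_1\geq(1-\delta)|W|$ for all $W\subseteq[m]$ with $|W|\leq k$. The part of $v$ \emph{covered} by $S$ is
$$z(v,S)=\|\mu_v\wedge\mu_S\|_1.$$
\end{definition}

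If each $\mu_u$ is uniform on a set, and these sets have equal size, then an expanding family is a lossless expander. If the sets have the form $\{(i,c_i)\}$ for the words $c$ of a code, then $1-z(v,S)$ is the distance between a codeword and a coalition used in \cite{SWGM}, divided by the code length. The weighted notion, and the use of random signs in the next proof, come from the work of Indyk and Razenshteyn \cite{IR} on the case $p=1$ of \eqref{rip}.

\begin{lemma}\label{reduction}
There is a $(2n,4\ep)$-expanding family of $m$ vectors in $\R^N$, both for $N=2s(m,n,\ep)+2$ and for $N=N_1(m,n,\ep)$.
\end{lemma}

\begin{proof}
In each case we first find $a_1,\ldots,a_m\in\R^N$ with $\|a_u\|_1=1$ and
\begin{equation}\label{signs}
\Big\|\sum_{u\in W}\sigma_ua_u\Big\|_1\geq(1-2\ep)|W|\qquad\text{for all $|W|\leq2n$ and $\sigma\in\{\pm1\}^W$}.
\end{equation}
For a matrix satisfying \eqref{rip} with $p=1$, take the normalized columns. The left side of \eqref{signs} is then at least $\frac{1-\ep}{1+\ep}|W|$.

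Now take a scheme of length $s$. Once all its coins are fixed, the query algorithm outputs one of the $2s+2$ functions $0$, $1$, $x_i$, $1-x_i$ of the stored string. Let $a_u$ be the distribution of this function on the query $u$. One of the two sign classes of $\sigma$ has at most $n$ elements. Call it $S$, and assume by symmetry that its sign is $+1$. Let $h\in\{\pm1\}^{2s+2}$ be $+1$ exactly at the functions that take the value $1$ on $x(S)$. Correctness of the scheme gives $\sigma_u\langle a_u,h\rangle\geq1-2\ep$ for all $u\in W$. Summing over $u$ proves \eqref{signs}.

Put $\mu_u(i)=|a_u(i)|$. For independent uniform signs and each coordinate $i$,
$$\E\Big|\sum_{u\in W}\sigma_ua_u(i)\Big|\leq\Big(\sum_{u\in W}\mu_u(i)^2\Big)^{1/2}\leq\Big(\mu_W(i)\sum_{u\in W}\mu_u(i)\Big)^{1/2}\leq\frac12\Big(\mu_W(i)+\sum_{u\in W}\mu_u(i)\Big).$$
Summing over $i$ and using \eqref{signs}, we get $(1-2\ep)|W|\leq(\|\mu_W\|_1+|W|)/2$, as required.
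\end{proof}

\begin{lemma}\label{cover}
Consider a $(2n,\delta)$-expanding family and a set $S\subseteq[m]$ with $|S|\leq n$. Put $f_v=(\mu_v-\mu_S)_+$, so that $\|f_v\|_1=1-z(v,S)$.
\begin{enumerate}
\item[(a)] If $u\neq v$, then $\|\mu_u\wedge\mu_v\|_1\leq2\delta$.
\item[(b)] Fewer than $n$ elements $v\notin S$ satisfy $z(v,S)>2\delta$.
\item[(c)] For all $u$ and $v$, we have $z(v,S\cup\{u\})=z(v,S)+\|f_u\wedge f_v\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\|\mu_u\wedge\mu_v\|_1=2-\|\mu_{\{u,v\}}\|_1$. If $S'$ were a set of $n$ elements as in (b), then
$$\|\mu_{S\cup S'}\|_1\leq\|\mu_S\|_1+\sum_{v\in S'}\|f_v\|_1<|S|+(1-2\delta)n\leq(1-\delta)(|S|+n),$$
contrary to expansion. For (c), apply the identity $\min\{a,\max\{b,c\}\}=\min\{a,c\}+\min\{(a-c)_+,(b-c)_+\}$ in every coordinate.
\end{proof}

The next lemma is the counting form of the own-pattern argument. For orientation, two random $b$-subsets of a set of size $b^2/K$ have $K$ common points on average. The lemma says that, in the sense of exponential moments, no large family of nonnegative vectors overlaps much less. From now on $C=10^4$. We make no attempt to optimize constants.

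\begin{lemma}\label{pattern}
Let $0<K\leq b$, $\rho=K/b$ and $N\leq b^2/K$. Let $g_u\in[0,G]^N$, $u\in H$, be finitely many vectors with $\|g_u\|_1=b$. Let $\pi$ be a probability distribution on $H$ with
\begin{equation}\label{flat}
\max_u\pi_u\leq4^{-G}(\rho/128)^{4K+1}.
\end{equation}
Then, summing over ordered pairs,
$$\sum_{u\neq v}\pi_u\pi_v\big(e^{C\|g_u\wedge g_v\|_1}-1\big)\geq e^K-1.$$
\end{lemma}

\begin{proof}
A \emph{pattern} is a vector $P\in\mathbb{Z}_{\geq0}^N$, and its \emph{weight} is $|P|=\sum_iP_i$. Let $\ma{P}$ be the set of patterns with
$$|P|\geq K/2\qquad\text{and}\qquad|P|-\max_iP_i\leq4K.$$
Every $P\in\ma{P}$ is nonzero and has $|\supp P|\leq4K+1$.

Draw a random pattern $X$ from $g_u$ as follows. Its coordinates are independent. If $g_u(i)>0$, then $X_i=\lceil g_u(i)\rceil$ with probability $\rho g_u(i)/\lceil g_u(i)\rceil$. In all other cases $X_i=0$. Then $\E|X|=\rho b=K$. Write $Q_u(P)=\Pr[X=P]$ and define
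$$\phi_u(P)=|P|\,Q_u(P),\qquad\nu(P)=\rho^{2|\supp P|}\,2^{-|P|},\qquad\kappa(u,v)=\sum_{P\in\ma{P}}\frac{\phi_u(P)\phi_v(P)}{\nu(P)}.$$
So $\kappa(u,v)$ is a weighted count of the patterns common to $u$ and $v$. We estimate it in three steps.

\emph{Step 1: all pairs.} The patterns with $|P|<K/2$ contribute at most $K/2$ to $\E|X|$. By independence and Markov's inequality, those with $|P|-\max_iP_i>4K$ contribute at most
$$\sum_i\E[X_i]\cdot\Pr\big[\,|X|-X_i>4K\,\big]\leq K/4.$$
Hence
\begin{equation}\label{mass}
K/4\leq\sum_{P\in\ma{P}}\phi_u(P)\leq K.
\end{equation}
Since $\rho^2N\leq K$, we also have $\sum_{P\neq0}\nu(P)=(1+\rho^2)^N-1\leq e^K-1$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{all}
\sum_{u,v}\pi_u\pi_v\kappa(u,v)=\sum_{P\in\ma{P}}\frac{\big(\sum_u\pi_u\phi_u(P)\big)^2}{\nu(P)}\geq\frac{K^2}{16(e^K-1)}.
\end{equation}

\emph{Step 2: own patterns.} An own pattern contributes to \eqref{all} only through a term with $u=v$. We bound all these terms. If $P\in\ma{P}$ and $Q_u(P)>0$, then $|P|\leq4K+G+1$ and $Q_u(P)\leq\rho^{|\supp P|}$. Therefore
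$$\frac{\phi_u(P)}{\nu(P)}\leq4^{|P|}\rho^{-|\supp P|}\leq4^G(4/\rho)^{4K+1}.$$
By \eqref{mass}, \eqref{flat} and the inequality $e^K-1\leq Ke^K$,
$$\sum_u\pi_u^2\kappa(u,u)\leq K\cdot32^{-(4K+1)}\leq\frac{Ke^{-K}}{32}\leq\frac{K^2}{32(e^K-1)}.$$
Subtracting this from \eqref{all}, we obtain
\begin{equation}\label{off}
\sum_{u\neq v}\pi_u\pi_v\kappa(u,v)\geq\frac{K^2}{32(e^K-1)}.
\end{equation}

\emph{Step 3: shared patterns force overlap.} Fix $u,v$ and put $y=g_u\wedge g_v$. Let $P\in\ma{P}$ satisfy $Q_u(P)Q_v(P)>0$, and let $I=\supp P$. For $i\in I$ we have $P_i=\lceil g_u(i)\rceil=\lceil g_v(i)\rceil=\lceil y_i\rceil$. Thus $P$ is determined by the nonempty set $I\subseteq\supp y$, and
$$Q_u(P)Q_v(P)\leq\prod_{i\in I}\rho^2\,\frac{g_u(i)g_v(i)}{\lceil y_i\rceil^2}\leq\rho^{2|I|}\prod_{i\in I}\min\{1,y_i\}.$$
We have $|P|^2\leq e^{|P|}$, $e^{2K}\leq e^{4|P|}$ and $32\leq32^{|P|}$. Since $64e^5<C$, it follows that
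$$32e^{2K}\,\frac{\phi_u(P)\phi_v(P)}{\nu(P)}\leq\prod_{i\in I}C^{\lceil y_i\rceil}\min\{1,y_i\}.$$
For every $r>0$ we have $1+C^{\lceil r\rceil}\min\{1,r\}\leq e^{Cr}$. This is clear for $r\leq1$, and for $r>1$ the left side is at most $1+C^{2r}\leq(1+C^2)^r\leq e^{Cr}$. Summing over all nonempty $I\subseteq\supp y$ therefore gives
$$32e^{2K}\kappa(u,v)\leq e^{C\|y\|_1}-1.$$
By \eqref{off}, the sum in the statement is at least $(Ke^K)^2/(e^K-1)\geq e^K-1$.
\end{proof}

\section{The lower bound}
\label{lower}

In this section we bound the dimension of an expanding family and deduce the bound for schemes. Put
$$\delta_0=\frac1{20C},\qquad K(\delta)=\frac{\ln(m/n)}{20(n+\ln(1/\delta))}.$$
Call $\delta$ \emph{admissible} if $\sqrt{n/m}\leq\delta\leq\delta_0$. We will need the following elementary estimates twice. They are checked in the Appendix.

\begin{lemma}\label{numbers}
\begin{enumerate}
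\item[(a)] If $\delta$ is admissible and $K=K(\delta)$, then $nK\geq1/20$ and
\begin{equation}\label{large}
m\geq4e^{nK}(n/\delta)^{4K+1}.
\end{equation}
\item[(b)] Let $\ep\leq\delta_0$ and $N\geq n/2$. Suppose that every admissible $\delta\geq\ep$ satisfies
\begin{equation}\label{goal}
N>\min\Big\{\frac m4,\ \frac{\delta_0^2\,n^2K(\delta)}{\delta^2}\Big\}.
\end{equation}
Then $N\geq\delta_0^2B(m,n,\ep)/40$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{expanding}
Let $\ep\leq\delta_0$. If there is a $(2n,\ep)$-expanding family of $m$ vectors in $\R^N$, then $N\geq\delta_0^2B(m,n,\ep)/40$.
\end{theorem}

\begin{proof}
The entries of $\mu_{[n]}$ are at most $1$, so $N\geq(1-\ep)n\geq n/2$. Fix an admissible $\delta\geq\ep$ and put $K=K(\delta)$. The family is also $(2n,\delta)$-expanding. By Lemma \ref{numbers}(b) it is enough to prove \eqref{goal}. Suppose that it fails, and set
$$\beta=\frac{nK}{10\delta},\qquad b=\frac{\beta}{2C}=\frac{\delta_0nK}{\delta},\qquad\rho=\frac Kb=\frac{\delta}{\delta_0n},\qquad G=4b\delta=4\delta_0nK.$$
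Then $\rho\leq1$, $N\leq b^2/K$ and $N\leq m/4$.

By Lemma \ref{cover}(a), in each coordinate at most one vector has an entry larger than $2\delta$. Let $U$ be the set of those $v$ for which all entries of $\mu_v$ are at most $2\delta$. Then $|U|\geq m-N\geq m/2$. For $S\subseteq U$ define the potential
$$\Phi(S)=\sum_{v\in U}\exp\big(\beta\min\{z(v,S),4\delta\}\big).$$
We claim that whenever $|S|<n$, some $u\in U\setminus S$ satisfies
\begin{equation}\label{growth}
\Phi(S\cup\{u\})\geq e^{K/2}\,\Phi(S).
\end{equation}
Starting from $\Phi(\emptyset)=|U|$ and using the claim $n$ times, we reach a set with potential at least $e^{nK/2}|U|$. But the potential never exceeds $e^{4\beta\delta}|U|=e^{2nK/5}|U|$. So the claim gives the desired contradiction.

To prove the claim, let $H=\{v\in U:z(v,S)\leq2\delta\}$. This set is disjoint from $S$, because $z(v,S)=1$ for $v\in S$. By Lemma \ref{cover}(b) we have $|U\setminus H|<2n$. By \eqref{large}, the elements of $U\setminus H$ contribute at most $2ne^{nK}\leq m/4\leq\Phi(S)/2$ to the potential. Hence
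$$\Phi'=\sum_{v\in H}e^{\beta z(v,S)}\geq\Phi(S)/2\geq m/4.$$
For $v\in H$ put
$$\pi_v=\frac{e^{\beta z(v,S)}}{\Phi'},\qquad f_v=(\mu_v-\mu_S)_+,\qquad g_v=\frac{b\,f_v}{\|f_v\|_1}.$$
Since $\|f_v\|_1\geq1-2\delta\geq1/2$, we have $g_v\leq2bf_v$ in every coordinate. Consequently $g_v\in[0,G]^N$, and
$$C\|g_u\wedge g_v\|_1\leq\beta\|f_u\wedge f_v\|_1.$$
Moreover $4^Ge^{2\beta\delta}\leq e^{nK}$, so \eqref{large} gives
$$\pi_v\leq\frac{4e^{2\beta\delta}}{m}\leq4^{-G}(\delta/n)^{4K+1}\leq4^{-G}(\rho/128)^{4K+1}.$$
Thus Lemma \ref{pattern} applies.

For distinct $u,v\in H$, parts (a) and (c) of Lemma \ref{cover} show that
$$z(v,S\cup\{u\})=z(v,S)+\|f_u\wedge f_v\|_1\leq4\delta.$$
So adding $u$ to $S$ multiplies the term of $v$ in the potential by exactly $e^{\beta\|f_u\wedge f_v\|_1}$. No other term decreases. Averaging over $u$ and applying Lemma \ref{pattern}, we get
$$\sum_{u\in H}\pi_u\big(\Phi(S\cup\{u\})-\Phi(S)\big)\geq\Phi'\sum_{u\neq v}\pi_u\pi_v\big(e^{\beta\|f_u\wedge f_v\|_1}-1\big)\geq\frac{\Phi(S)}{2}(e^K-1).$$
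Since $(1+e^K)/2\geq e^{K/2}$, some $u\in H$ satisfies \eqref{growth}.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for all $1\leq n\leq m$ and $0<\ep\leq1/4$,
$$s(m,n,\ep)\geq c\min\Big\{m,\ \frac{n\ln(em/n)}{\ep^2}\cdot\frac{n}{n+\ln(1/\ep)}\Big\}.$$
\end{theorem}

\begin{proof}
Write $s=s(m,n,\ep)$. Different sets are stored as different strings, so $2^s\geq\max\{2^n,\binom mn\}$. This gives
\begin{equation}\label{counting}
s\geq\max\{n,n\ln(m/n)\}\geq\tfrac12n\ln(em/n),
\end{equation}
which proves the theorem for $\ep>\delta_0/4$. For $\ep\leq\delta_0/4$, Lemma \ref{reduction} and Theorem \ref{expanding} give
$$4s\geq2s+2\geq\frac{\delta_0^2}{40}B(m,n,4\ep)\geq\frac{\delta_0^2}{640}B(m,n,\ep).$$
This completes the proof.
\end{proof}

\begin{remark}
In the range of Theorem \ref{oldlower}, the new bound is larger by a factor of order $\ep^{-1}\min\{n,\ln(1/\ep)\}$. Theorem \ref{expanding} applies in particular to lossless expanders. For unweighted graphs, closely related bounds on dispersers and extractors are due to Radhakrishnan and Ta-Shma \cite{RT}; see also \cite{CRVW}. Weights cannot be avoided here, because a query algorithm may probe with an arbitrary distribution.
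\end{remark}

\section{Tight bound for restricted isometries}
\label{ripsection}

\begin{theorem}\label{riptheorem}
Let $p\in\{1,2\}$ and $\ep\leq\delta_0/4$. Then $N_p(m,n,\ep)=\Omega(B(m,n,\ep))$. If in addition $\ep\geq e^{-n}$, then
$$N_p(m,n,\ep)=\Theta\Big(\min\Big\{m,\ \frac{n\ln(em/n)}{\ep^2}\Big\}\Big).$$
\end{theorem}

The case $p=1$ needs nothing new. For $p=2$, monomials of degree $t$ take the place of patterns, and a rank bound takes the place of the count of own patterns. The next lemma is a form of Welch's inequality \cite{Welch}. The same use of tensor powers appears in \cite{Alon}.

\begin{lemma}\label{welch}
Let $h_1,\ldots,h_m\in\R^N$ be unit vectors, let $t\geq1$ be an integer, and suppose that $R=\binom{N+t-1}{t}\leq m/4$. Then at least $m/2$ indices $v$ satisfy
$$\sum_{u\neq v}\langle h_u,h_v\rangle^{2t}\geq\frac{m}{4R}.$$
\end{lemma}

\begin{proof}
Let $D$ be the set of the other indices. The matrix $(\langle h_u,h_v\rangle^t)_{u,v\in D}$ is the Gram matrix of the symmetric tensors $h_u^{\otimes t}$. It has rank at most $R$ and trace $|D|$, so the sum of the squares of its entries is at least $|D|^2/R$. By the definition of $D$, this sum is at most $|D|(1+m/(4R))$. Hence $|D|\leq R+m/4\leq m/2$.
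\end{proof}

\begin{proof}[Proof of Theorem \ref{riptheorem}]
The upper bound follows from Theorem \ref{ripupper} and the identity matrix. For $p=1$, the lower bound follows from Lemma \ref{reduction} and Theorem \ref{expanding}.

Let $p=2$, and let $A$ be an $N\times m$ matrix satisfying \eqref{rip}, with columns $a_u$. Any $n$ columns are independent, so $N\geq n$. Fix an admissible $\delta\geq\ep$ and put $K=K(\delta)$. By Lemma \ref{numbers}(b) it is enough to prove \eqref{goal}, so suppose that it fails. Applying \eqref{rip} to the sum and the difference of two unit vectors with disjoint supports, and then scaling, we find that
\begin{equation}\label{polar}
|\langle Ax,Ay\rangle|\leq\delta\|x\|_2\|y\|_2
\end{equation}
whenever $x$ and $y$ have disjoint supports of size at most $n$. Put $\gamma_{uv}=\langle a_u,a_v\rangle$ for $u\neq v$, and $\gamma_{vv}=0$. Then $|\gamma_{uv}|\leq\delta$.

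Choose $u_1,\ldots,u_n\in[m]$ and $\sigma_1,\ldots,\sigma_n\in\{\pm1\}$ independently and uniformly. With $e_u$ denoting the standard basis vectors, set
$$x=\sum_{j=1}^n\sigma_je_{u_j},\qquad Z_v=\sum_{j=1}^n\sigma_j\gamma_{u_jv},\qquad Y=|\{v:|Z_v|>2\delta\}|.$$
We obtain incompatible bounds on $\E Y$ in three steps.

\emph{Step 1: $\E Y\leq3n$.} The quantity $\|x\|_2^2-n$ is at most the number of ordered pairs $j\neq j'$ with $u_j=u_{j'}$. This number has mean less than $n^2/m$, so $\Pr[\|x\|_2^2>4n]\leq n/m$. Suppose that $\|x\|_2^2\leq4n$. For $v\notin\{u_1,\ldots,u_n\}$ we have $Z_v=\langle Ax,a_v\rangle$. If $n$ such indices had $|Z_v|>2\delta$, then the sum $y$ of the corresponding vectors $\operatorname{sgn}(Z_v)e_v$ would satisfy $\langle Ax,Ay\rangle>2\delta n\geq\delta\|x\|_2\|y\|_2$, contrary to \eqref{polar}. So $Y\leq2n$ in this case, and $\E Y\leq2n+m\cdot n/m=3n$.

\emph{Step 2: an exponential moment.} Put $t=\lceil K\rceil$, $\beta=nK/(3\delta)$ and $M=2\delta_0^2n^2K/\delta^2$. Since \eqref{goal} fails and $t-1<K\leq M/2$, we have $N+t-1\leq M$. Hence $R=\binom{N+t-1}{t}\leq M^t/t!$. If $t=1$, then $R=N\leq m/4$. If $t\geq2$, then $K\leq t\leq2K$, and \eqref{large} gives
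$$R\leq(eM/t)^t\leq(n/\delta)^{2t}\leq(n/\delta)^{4K}\leq m/4.$$
So Lemma \ref{welch} applies to the normalized columns. Let $v$ be one of the indices it provides, and put $\xi_j=\sigma_j\gamma_{u_jv}$. These variables are independent, identically distributed, symmetric and bounded by $\delta$ in absolute value. Since $\|a_u\|_2\|a_v\|_2\geq1/2$, we have $\E\xi_1^{2t}\geq4^{-t}/(4R)$. Let $\psi=\E e^{\beta\xi_1}=\E\cosh(\beta\xi_1)$. Using $(2t)!\leq4^t(t!)^2$ and $t!\leq t^t$, we get
$$\psi-1\geq\frac{\beta^{2t}}{(2t)!\,4^{t+1}R}\geq\Big(\frac{\beta^2}{64tM}\Big)^t=\Big(\frac{K}{1152\,\delta_0^2\,t}\Big)^t\geq\Big(\frac{8K}{t}\Big)^t.$$
For $t=1$ the last expression is $8K\geq e^K-1$. For $t\geq2$ it is at least $4^t\geq e^K$. In both cases $\psi\geq e^K$.

\emph{Step 3: $\E Y>3n$.} Keep the same $v$ and let $T_j=\xi_1+\cdots+\xi_j$. Let $\ma{E}$ be the event that $T_j>2\delta$ for some $j\leq n$. Stop the martingale $e^{\beta T_j}\psi^{-j}$ at the first such $j$, or at $n$ if there is none. On $\ma{E}$ the stopped value is at most $e^{3\beta\delta}=e^{nK}$. Outside $\ma{E}$ it is at most $e^{2\beta\delta-nK}=e^{-nK/3}$. Its mean is $1$, and $nK\geq1/20$, so
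$$\Pr[\ma{E}]\geq(1-e^{-nK/3})e^{-nK}\geq e^{-nK}/61.$$
Given the past, the sum of the steps after the stopping time is symmetric. Hence $\Pr[T_n>2\delta]\geq\Pr[\ma{E}]/2$. As $Z_v=T_n$ is symmetric, $\Pr[|Z_v|>2\delta]\geq\Pr[\ma{E}]$. This holds for at least $m/2$ indices $v$. By \eqref{large},
$$\E Y\geq\frac{m}{122}\,e^{-nK}\geq\frac{4n}{122\,\delta}>3n,$$
which contradicts Step 1.
\end{proof}

\section{The upper bound}
\label{upper}

The two constructions in this section are not new. The first is the expander scheme of \cite{BMRV}. We include a proof because we need $\ln(em/n)$ in place of $\ln m$. The second is the polynomial construction of Kautz and Singleton \cite{KS}, a version of which is also used in \cite{BMRV}.

\begin{theorem}\label{constructions}
\begin{enumerate}
\item[(a)] $s(m,n,\ep)\leq\min\{m,\,68n\ep^{-2}\ln(em/n)\}$.
\item[(b)] If $t$ is a positive integer and $q$ is a prime power with $q^t\geq m$ and $q\geq nt/\ep$, then $s(m,n,\ep)\leq q^2$.
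\end{enumerate}
\end{theorem}

\begin{proof}
The bit vector gives $s\leq m$. In both other schemes, each key $u$ receives a word $c^u\in[q]^\ell$ and the set $F_u=\{(i,c^u_i):i\in[\ell]\}$. We store the indicator of a set $T\subseteq[\ell]\times[q]$, and accept $u$ if a uniformly random point of $F_u$ lies in $T$. Write $F_W=\bigcup_{u\in W}F_u$.

(a) Put $\delta=\ep/2$, $\ell=\lceil\delta^{-1}\ln(em/n)\rceil$ and $q=\lceil2e^2n/\delta\rceil$, so that $\ell q\leq68n\ep^{-2}\ln(em/n)$. Choose the words independently and uniformly. For a set $W$ of $k\leq2n$ keys, expose their $k\ell$ points one at a time. Each repeats an earlier point with conditional probability at most $k/q$. By the Chernoff bound, at least $\delta k\ell$ repeats occur with probability at most
$$\Big(\frac{ek}{\delta q}\Big)^{\delta\ell k}\leq\Big(\frac{k}{2en}\Big)^{\delta\ell k}\leq\Big(\frac{k}{2em}\Big)^k.$$
There are at most $(em/k)^k$ such sets, and $\sum_{k=1}^{2n}2^{-k}<1$. So we can fix words with $|F_W|\geq(1-\delta)\ell|W|$ for all $|W|\leq2n$.

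Given $S$, start with $W=S$. As long as some $v\notin W$ has $|F_v\cap F_W|>\ep\ell$, add it to $W$. After $n$ additions we would have $|F_W|<\ell|S|+(1-2\delta)\ell n\leq(1-\delta)\ell|W|$, so the process stops with $|W|<2n$. For every nonempty $W'\subseteq W$, at least $2|F_{W'}|-\ell|W'|\geq(1-\ep)\ell|W'|$ points belong to exactly one $F_u$ with $u\in W'$. Hence some member of $W'$ has at least $(1-\ep)\ell$ such points. Removing these members one at a time, we obtain pairwise disjoint sets $F'_u\subseteq F_u$, $u\in W$, each of size at least $(1-\ep)\ell$. Take $T=\bigcup_{u\in S}F'_u$. A key $u\in W$ is answered correctly on all of $F'_u$. A key $u\notin W$ has $|F_u\cap T|\leq|F_u\cap F_W|\leq\ep\ell$.

(b) Take $\ell=q$, let the words be the value tables of distinct polynomials of degree less than $t$ over $\mathbb{F}_q$, and put $T=F_S$. Keys in $S$ are always accepted. Any other key has $|F_u\cap T|\leq n(t-1)\leq\ep q$.
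\end{proof}

\begin{corollary}\label{tight}
Formula \eqref{headline} holds. Moreover, if $m\leq\ep^{-t}$ for a fixed positive integer $t$, then $s(m,n,\ep)=\Theta_t(B(m,n,\ep))$ for every $n$.
\end{corollary}

\begin{proof}
If $n\geq\ln(1/\ep)$, then $n/(n+\ln(1/\ep))\geq1/2$, and both claims follow from Theorems \ref{main} and \ref{constructions}(a). Now let $n<\ln(1/\ep)$ and $m\leq\ep^{-t}$. Take a power of two $q$ between $nt/\ep$ and $2nt/\ep$. Theorem \ref{constructions} gives $s\leq\min\{m,4t^2n^2/\ep^2\}$. The second term in the definition of $B$ is at least $n^2\ln(em/n)/(2\ep^2\ln(1/\ep))$. This is at least $n^2/(2\ep^2)$ if $m\geq n/\ep$, and at least $n^2/(2\ep)\geq m/2$ otherwise. So $B\geq\frac12\min\{m,n^2/\ep^2\}$, and Theorem \ref{main} finishes the proof.
\end{proof}

\begin{remark}
Let $\ep\to0$, $m=\lfloor\ep^{-3}\rfloor$ and $n=o(\ln(1/\ep))$. Then $s\leq36n^2/\ep^2$, which is of smaller order than the right side of \eqref{headline}. So the condition $n\geq\ln(1/\ep)$ cannot be relaxed by more than a constant factor.
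\end{remark}

Our last corollary says when the bit vector is optimal up to a constant factor. It has no restriction on the parameters. The analogous threshold for cover-free families is the subject of a conjecture in \cite{EFF}, for which see the recent papers \cite{HL} and \cite{HZ}.

\begin{corollary}
Put $L=\ln(em/n)$, $\ep_*=\sqrt{(n/m)\min\{n,L\}}$ and $\lambda=\ep/\ep_*$. If $\lambda\leq1$, then $s(m,n,\ep)=\Theta(m)$. If $\lambda\geq1$, then $s(m,n,\ep)$ is $\Omega(m\lambda^{-2})$ and $O(m\lambda^{-2/3})$. In particular, $s(m,n,\ep)=\Theta(m)$ if and only if $\ep=O(\ep_*)$.
\end{corollary}

\begin{proof}
Let $\lambda\geq1$. Then $\ep\geq\sqrt{n/m}$, so $\ln(1/\ep)\leq L$. The second term in the definition of $B$ is therefore at least $n\min\{n,L\}/(2\ep^2)=m/(2\lambda^2)$, and Theorem \ref{main} gives the lower bound. If $n\geq L$, then $s\leq68m/\lambda^2$ by Theorem \ref{constructions}(a). If $n<L$, then $n/\ep=\sqrt m/\lambda$, and in particular $\lambda\leq\sqrt m$. Theorem \ref{constructions}(b) with $t=3$ gives $s\leq4\max\{m^{2/3},9m/\lambda^2\}\leq36m\lambda^{-2/3}$.

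Let $\lambda\leq1$. If $\ep_*\leq1/4$, then $s(m,n,\ep)\geq s(m,n,\ep_*)=\Omega(m)$. Otherwise $m<16nL$, and \eqref{counting} gives $s>m/32$.
\end{proof}

\section{Conclusions}
\label{concl}

We have determined, up to a constant factor, the length of one-probe membership schemes for all $\ep\geq e^{-n}$. For small $\ep$ in the same range, we have determined the number of rows of restricted isometries in $\ell_1$ and $\ell_2$. In each case the better of the identity and the random construction is optimal.

One range is not settled. If $n$ is much smaller than $\ln(1/\ep)$ and $m$ is superpolynomial in $1/\ep$, our bounds may differ by a factor of order $\ln(1/\ep)/n$. For $n=1$ this mirrors the gap between $1/w^2$ and $\ln w/w^2$ for the rate of frameproof codes \cite{SWGM}. By the observation in Section \ref{intro}, schemes of length $o(\ep^{-2})\ln m$ for $n=1$ and all large $m$ would give binary $w$-frameproof codes of rate $\omega(1/w^2)$. It would also be interesting to find the exact dependence on $\ep$ when two or more probes are allowed.

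\appendix

We prove Lemma \ref{numbers}.

(a) Put $\Lambda=\ln(m/n)$ and $r=\ln(1/\delta)$. Admissibility gives $\Lambda\geq2r$ and $r\geq12$. Since $2nr\geq n+r$, we have $nK\geq2nr/(20(n+r))\geq1/20$. After dividing by $n$ and taking logarithms, \eqref{large} reads
$$\ln4+r+K(n+4\ln n+4r)\leq\Lambda.$$
The first term is at most $\Lambda/4$, the second is at most $\Lambda/2$, and the third is at most $5K(n+r)=\Lambda/4$.

(b) Write $B=B(m,n,\ep)$ and recall that $B\leq m$. There are three cases.
\begin{enumerate}
\item If $\sqrt{n/m}\leq\ep$, take $\delta=\ep$. Then $\ln(m/n)\geq\frac12\ln(em/n)$, so $n^2K(\delta)/\delta^2\geq B/40$. Now \eqref{goal} gives the claim.
\item If $\ep<\sqrt{n/m}\leq\delta_0$, take $\delta=\sqrt{n/m}$. By part (a), $n^2K(\delta)/\delta^2=m\cdot nK(\delta)\geq m/20$. Again \eqref{goal} gives the claim.
\item If $\sqrt{n/m}>\delta_0$, then $N\geq n/2>\delta_0^2m/2$.
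\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Alon}
N.~Alon, ``Perturbed identity matrices have high rank: proof and applications,'' \emph{Combin. Probab. Comput.}, vol.~18, pp. 3--15, 2009.

\bibitem{BGIKS}
R.~Berinde, A.~C. Gilbert, P.~Indyk, H.~Karloff, and M.~J. Strauss, ``Combining geometry and combinatorics: a unified approach to sparse signal recovery,'' in \emph{Proc. 46th Allerton Conf. Communication, Control, and Computing}, 2008, pp. 798--805.

\bibitem{BMRV}
H.~Buhrman, P.~B. Miltersen, J.~Radhakrishnan, and S.~Venkatesh, ``Are bitvectors optimal?'' \emph{SIAM J. Comput.}, vol.~31, no.~6, pp. 1723--1744, 2002. Preliminary version in \emph{Proc. STOC}, 2000.

\bibitem{CT}
E.~J. Cand\`es and T.~Tao, ``Decoding by linear programming,'' \emph{IEEE Trans. Inform. Theory}, vol.~51, no.~12, pp. 4203--4215, 2005.

\bibitem{CRVW}
M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson, ``Randomness conductors and constant-degree lossless expanders,'' in \emph{Proc. STOC}, 2002, pp. 659--668.

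\bibitem{DIPW}
K.~Do~Ba, P.~Indyk, E.~Price, and D.~P. Woodruff, ``Lower bounds for sparse recovery,'' in \emph{Proc. SODA}, 2010, pp. 1190--1197.

\bibitem{DR}
A.~G. D'yachkov and V.~V. Rykov, ``Bounds on the length of disjunctive codes,'' \emph{Problemy Peredachi Informatsii}, vol.~18, no.~3, pp. 7--13, 1982.

\bibitem{EFF}
P.~Erd\H{o}s, P.~Frankl, and Z.~F\"uredi, ``Families of finite sets in which no set is covered by the union of $r$ others,'' \emph{Israel J. Math.}, vol.~51, pp. 79--89, 1985.

\bibitem{FR}
S.~Foucart and H.~Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.

\bibitem{Fur}
Z.~F\"uredi, ``On $r$-cover-free families,'' \emph{J. Combin. Theory Ser. A}, vol.~73, pp. 172--173, 1996.

\bibitem{HZ}
Y.~Hu and L.~Zhang, ``A proof of the strong Erd\H{o}s--Frankl--F\"uredi cover-free conjecture,'' arXiv:2610.24442, 2026.

\bibitem{HL}
X.~Huang and H.~Liu, ``The asymptotic Erd\H{o}s--Frankl--F\"uredi cover-free conjecture,'' arXiv:2610.22021, 2026.

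\bibitem{IR}
P.~Indyk and I.~Razenshteyn, ``On model-based RIP-1 matrices,'' in \emph{Proc. ICALP}, 2013, pp. 564--575.

\bibitem{KS}
W.~H. Kautz and R.~C. Singleton, ``Nonrandom binary superimposed codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~10, no.~4, pp. 363--377, 1964.

\bibitem{survey}
P.~K. Nicholson, V.~Raman, and S.~S. Rao, ``A survey of data structures in the bitprobe model,'' in \emph{Space-Efficient Data Structures, Streams, and Algorithms}, LNCS 8066. Springer, 2013, pp. 303--318.

\bibitem{RT}
J.~Radhakrishnan and A.~Ta-Shma, ``Bounds for dispersers, extractors, and depth-two superconcentrators,'' \emph{SIAM J. Discrete Math.}, vol.~13, no.~1, pp. 2--24, 2000.

\bibitem{Rus}
M.~Ruszink\'o, ``On the upper bound of the size of the $r$-cover-free families,'' \emph{J. Combin. Theory Ser. A}, vol.~66, pp. 302--310, 1994.

\bibitem{SWGM}
C.~Shangguan, X.~Wang, G.~Ge, and Y.~Miao, ``New bounds for frameproof codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~63, no.~11, pp. 7247--7252, 2017. Preprint on arXiv, 2014.

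\bibitem{TaShma}
A.~Ta-Shma, ``Storing information with extractors,'' \emph{Inform. Process. Lett.}, vol.~83, no.~5, pp. 267--274, 2002.

\bibitem{Welch}
L.~R. Welch, ``Lower bounds on the maximum cross correlation of signals,'' \emph{IEEE Trans. Inform. Theory}, vol.~20, no.~3, pp. 397--399, 1974.

\end{thebibliography}

\end{document}
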